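\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pf}{\mathrm{perf}}

\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theoremC*}{Theorem C}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
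\end{center}

\begin{center}
{\LARGE\textbf{The Irreducible Components of the\\[4pt] $\GL_h$ Rapoport-Zink Spaces}}

\vspace{1cm}

\begin{minipage}[c]{5in}
ABSTRACT: Fox proved that the irreducible components of the $\GL_4$ Rapoport-Zink space are projective lines. We study the components for $\GL_h$, for every $h$, every Newton polygon and every prime $p$, without passing to the perfection. A component is smooth exactly when its dimension is at most one. It is always birational to the product of a projective space and a variety $B$ that is not separably uniruled. We compute the dimension of $B$, which decides when the component is rational, and we show that $B$ is of general type if $p>h$. The supersingular components for $\GL_6$ are determined up to isomorphism. The results carry over to basic loci of unitary Shimura varieties at split primes.
\end{minipage}
\end{center}

\tableofcontents

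\section{Introduction}

This paper asks what kind of algebraic variety an irreducible component of a Rapoport-Zink space for $\GL_h$ is. The answer also applies to the basic locus of a unitary Shimura variety of any signature at a split prime.

Let $\G$ be a $p$-divisible group of height $h$ over an algebraically closed field $k$ of characteristic $p$. Its Rapoport-Zink space $\cN$ classifies $p$-divisible groups with a quasi-isogeny to $\G$ \cite{RZ}. The \'etale and multiplicative parts of $\G$ contribute only discrete factors to the reduced scheme $\cN_{red}$, so we assume that they vanish. The covariant isocrystal of $\G$ is then
$$N=\bigoplus_j N_{m_j,n_j}^{\,l_j}.$$
Here $N_{m,n}$ is simple of slope $m/(m+n)$, with $m,n\ge1$ coprime, and the slopes increase strictly with $j$. By Viehmann \cite{Vie}, the irreducible components of $\cN_{red}$ are mutually isomorphic projective varieties of dimension
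$$\delta=\sum_j\frac{(l_jm_j-1)(l_jn_j-1)+l_j-1}{2}+\sum_{i<j}l_il_jm_in_j .$$

For $N=N_{1,1}^2$ and $p$ odd, Fox \cite[Theorem A]{Fox} shows that the components are isomorphic to $\PP^1$. In general every component becomes rational after perfection, so one might hope that the components themselves are always rational. They are not, and the failure is measured by the integer
$$\beta=\sum_{j\,:\ l_j\ge2}\frac{(l_j+1)\big((l_j-1)m_jn_j-m_j-n_j+1\big)}{2}.$$

\begin{theoremA*}
Let $p$ be any prime, and let $Z$ be an irreducible component of $\cN_{red}$.
\begin{enumerate}
\item $Z$ is smooth if and only if $\delta\le1$. If $\delta=1$, then $Z\cong\PP^1$.
\item $Z$ is birational to $\PP^{\delta-\beta}\times B$, where $B$ is a unirational variety of dimension $\beta$ that is not separably uniruled.
\item If $p>h$, then $B$ is of general type.
\item The following are equivalent: $Z$ is rational; $Z$ is separably unirational; for every $j$, either $l_j=1$, or $l_j=2$ and $\min(m_j,n_j)=1$.
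\end{enumerate}
\end{theoremA*}

(The terms in (2) and (3) are recalled in Section \ref{notation}.) For supersingular $\G$, the theorem shows that Fox's example is the last one with smooth or rational components. In the next case we find the components up to isomorphism.

\begin{theoremB*}
Let $\G$ be supersingular of height $2g\ge4$. Then $Z$ is birational to $\PP^1\times B$, where $B$ has dimension $(g+1)(g-2)/2$ and is not separably uniruled. If $g\ge3$, then $Z$ is neither smooth nor rational.

If $g=3$, then $Z$ is isomorphic to the projective cone over the smooth surface
$$Y=\Big\{\textstyle\sum_{i=1}^3x_i^py_i=\sum_{i=1}^3x_iy_i^p=0\Big\}\subset\PP^2\times\PP^2\subset\PP^8 .$$
This surface is K3 for $p=2$, and has ample canonical bundle for $p$ odd.
\end{theoremB*}

The closest earlier result is in \cite{Vie}. Building on de Jong-Oort \cite{dJO}, Viehmann paves $\cN_{red}$ by affine spaces when $N$ is simple, and she decides when the \emph{connected} components of $\cN_{red}$ are smooth. For simple $N$ the connected components are irreducible, so Theorem A is due to her in that case. For other $N$ they are reducible, and her criterion does not address the individual components. In the supersingular case, the flag type quotients of Oda-Oort \cite{OO} and Li-Oort \cite{LO} give rational varieties that dominate the components. By Theorem A, such parametrizations are necessarily inseparable for $g\ge3$.

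Another line of work describes basic loci up to universal homeomorphism. G\"ortz-He \cite{GH} treat the cases of Coxeter type, which include Fox's. R. Shimada \cite{RSh} treats the basic $\GL_h$ spaces with $\dim\G=2$, or $\dim\G=3$ and $h\le8$, by stratifying them into products of Deligne-Lusztig varieties and affine spaces. Smoothness and rationality are not preserved by universal homeomorphisms, so these descriptions do not detect them. The actual scheme structure is studied by Fox-Howard-Imai \cite{FHI} for $\GU(2,n-2)$ at an inert prime. The surface $Y$ is one of the Frobenius incidence varieties of I. Shimada \cite{ISh}, and for $p=2$ it is Mukai's model of the K3 surface studied in \cite{DK}.

As in \cite{Fox}, we use Zink's windows to describe points over imperfect fields by lattices over Cohen rings. We also use Viehmann's description of lattices with $a$-number one, and the pencils of Moret-Bailly \cite{MB}. The main new step is to differentiate truncations of the generic lattice. The derivatives of one truncation recover the Frobenius pullback of another. Frobenius multiplies the order of a pole by $p$, while a derivative raises it by at most one. Going around a closed cycle of truncations therefore shows that they are constant along any separable covering family of rational curves.

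Finally, let $\mathcal M^{bas}$ be the reduced basic locus in the geometric special fiber of a $\GU(c,d)$ Shimura variety with $c,d\ge1$. We assume that $p$ splits in the imaginary quadratic field and that the level at $p$ is hyperspecial.

\begin{theoremC*}
Let $l=\gcd(c,d)$. If the level away from $p$ is small enough, every irreducible component of $\mathcal M^{bas}$ is isomorphic to the variety $Z$ attached to $N=N_{c/l,\,d/l}^{\,l}$. In particular, the components are rational if and only if $l=1$ or $\min(c,d)=2$. They are smooth if and only if $\min(c,d)=1$ or $c+d\le5$.
\end{theoremC*}

Fox's theorem also describes how the components meet and the Ekedahl-Oort strata, and we do not extend those two parts. We also do not know the best bound on $p$ in Theorem A(3). Some restriction is needed, because $B$ is birational to a K3 surface when $g=3$ and $p=2$.

\subsection{Notation}\label{notation}

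We put $d=\sum l_jn_j=\dim\G$ and $c=\sum l_jm_j=h-d$. Over a perfect field $\kappa$, the Dieudonn\'e ring $W(\kappa)[F,V]$ is denoted $\cD$. The isocrystal $N_{m,n}^l$ is spanned by vectors $e_{s,i}$, for $1\le s\le l$ and $i\in\Z$, with
$$Fe_{s,i}=e_{s,i+m},\qquad Ve_{s,i}=e_{s,i+n},\qquad pe_{s,i}=e_{s,i+m+n}.$$
Over $\kappa$, each of its elements has a unique Teichm\"uller expansion $\sum[z_{s,i}]e_{s,i}$.

A variety $B$ is \emph{separably uniruled} if $k(B)$ has a finite separable extension of the form $E(t)$, with $k\subset E$ and $t$ transcendental over $E$. It is \emph{of general type} if, in some degree, the pluricanonical forms that are regular on the smooth locus of every normal model of $k(B)$ define a birational map. For smooth projective $B$ this is the usual notion. A point is of general type and is not uniruled.

\section{From the Rapoport-Zink Space to Lattices over Imperfect Rings}

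Points over perfect fields cannot distinguish $Z$ from its purely inseparable covers. In this section we recall the tools that can: lattices over imperfect rings, and their derivatives.

\subsection{Dieudonn\'e Lattices}

Let $R$ be a perfect field over $k$, a finitely generated field over $k$, or a smooth $k$-algebra. Choose a $p$-adically complete flat $W(k)$-algebra $C=C(R)$ lifting $R$, with a lift $\sigma$ of Frobenius. When we adjoin a variable $t$ to $R$, we put $\sigma(t)=t^p$. If $R$ is a field, there is a faithfully flat $\sigma$-equivariant map $C\to W(R^\pf)$. Inclusions of lattices and lengths of quotients may therefore be checked over $R^\pf$.

The operators $F$ and $V^{-1}=p^{-1}F$ extend $\sigma$-linearly to $N\otimes C$, which we often denote again by $N$.

\begin{definition}
A \emph{Dieudonn\'e lattice} over $R$ is a pair $(M,L)$, where $L\subset N\otimes C$ is a finite projective $C$-module with $L[1/p]=N\otimes C$, and $M=C\cdot V^{-1}L$. We require that $pM\subset L\subset M$ and that $M/L$ be locally free over $R$.
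\end{definition}

Thus $M\cong\sigma^*L$. Either of $M$ and $L$ determines the other, and $L=VM$ if $R$ is perfect.

\begin{proposition}\label{dictionary}
\begin{enumerate}
\item The set $\cN(R)$ is in bijection with the set of Dieudonn\'e lattices over $R$, compatibly with $\sigma$-equivariant base change. If $X$ corresponds to $(M,L)$, then $\Lie X=M/L$ and $\Lie X^t=(L/pM)^\vee$.
\item Let $\partial\in\Der(R/k)$. Lift it to $C$, and let it act on $N\otimes C$ through $C$. Then $\partial M\subset M$, and $\partial$ induces an $R$-linear map
$$\theta(\partial):L/pM\to M/L .$$
The tangent bundle of $\cN\otimes k$ pulls back to $\Hom(L/pM,M/L)$, and $\theta$ is the differential of $\mathrm{Spec}\,R\to\cN\otimes k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the classification of formal $p$-divisible groups by windows \cite{Zink}, which holds for all $p$; see also \cite{dJ} and \cite[Section 2.2]{Fox}. The module $M$ is the value of the Dieudonn\'e crystal on $C$. The quasi-isogeny is horizontal, so the connection on $M$ is the restriction of $1\otimes d$. Hence $\theta$ is the Kodaira-Spencer map, and (2) is Grothendieck-Messing theory \cite{Mes, Ill}.
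\end{proof}

\subsection{Lattices with $a$-Number One}

Let $\Lambda\subset N$ be spanned by the $e_{s,i}$ with $i\ge0$ in all the isoclinic summands. Call $v\in\Lambda$ \emph{admissible} if, in each summand $N_{m,n}^l$, its coefficients $z_{1,0},\dots,z_{l,0}$ are linearly independent over $\F_{p^{m+n}}$.

\begin{proposition}[Viehmann {\cite[Section 4]{Vie}}]\label{viehmann}
The irreducible components of $\cN_{red}$ are projective of dimension $\delta$, and $\mathrm{Aut}(N,F)$ permutes them transitively. For one component $Z$, the dense open locus $Z^\circ\subset Z$ where the $a$-number is one satisfies
$$Z^\circ(k)=\{\cD v\mid v\text{ admissible}\}.$$
For admissible $v$, the quotient $\Lambda/\cD v$ has length $\delta$.
\end{proposition}

\section{Lines and Singular Points}

In this section we prove Theorem A(1). Each point of $Z^\circ$ lies on a canonical line. We show that if $Z$ is smooth along this line, then the line cannot move while one of its points stays fixed. We then construct such a motion when $\delta\ge2$. We may assume $\delta\ge1$, and then $c,d\ge2$.

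\subsection{The Line Through a Point}

For $M\in Z^\circ(k)$, put
$$M_1=FM+VM,\qquad M_2=F^{-1}M\cap V^{-1}M .$$
Both $M/M_1$ and $M_2/M$ have length one. Every Dieudonn\'e lattice properly containing $M$ contains $M_2$, since $F$ and $V$ are nilpotent on the quotient. The operator $F$ acts on $M/VM$ as one nilpotent block of size $d\ge2$, so its kernel $VM_2/VM$ lies in its image $M_1/VM$. By symmetry $FM_2\subset M_1$. Hence all lattices strictly between $M_1$ and $M_2$ are Dieudonn\'e lattices. They form a Moret-Bailly pencil $\ell_M$ through $M$.

This construction works over the reduced base $Z^\circ$. For the universal group $X$, the subgroup $\alpha(X)=X[F]\cap X[V]$ is flat of order $p$. Put $X_1=(X^t/\alpha(X^t))^t$ and $X_2=X/\alpha(X)$. The kernel $H$ of $X_1\to X_2$ is killed by $F$ and $V$, so its subgroups of order $p$ correspond to line subbundles of $\Lie H$. Dividing $X_1$ by them gives a morphism
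$$\widetilde Z=\PP(\Lie H)\longrightarrow Z .$$
The $\PP^1$-bundle $\widetilde Z\to Z^\circ$ has a section on which this morphism is the inclusion of $Z^\circ$.

Let $(M',L')$ be the varying lattice on the fiber over $M$. Since $\Lie H=VM_2/VM_1$ there, we have $L'/VM_1=\cO(-1)$ and $M'/M_1=\cO(-p)$. The bundles $\mathcal E=M'/L'$ and $\mathcal F=(L'/pM')^\vee$ therefore have filtrations with successive quotients
\begin{equation}\label{split}
\mathcal E:\ \ \cO(1),\ \cO^{d-2},\ \cO(-p),\qquad\qquad \mathcal F:\ \ \cO(1),\ \cO^{c-2},\ \cO(-p),
\end{equation}
beginning with the subbundles $VM_2/L'$ and $(L'/VM_1)^\vee$. The map $\theta$ identifies the tangent bundle of the fiber with the subbundle $\cO(1)\otimes\cO(1)$ of $\mathcal E\otimes\mathcal F$. So the fiber embeds in $Z$, and $\ell_M\cong\PP^1$. In particular, $Z=\ell_M\cong\PP^1$ if $\delta=1$.

\subsection{Deforming the Line}

\begin{lemma}\label{rigid}
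Suppose $Z$ is smooth along $\ell=\ell_M$, and let $\mathfrak n$ be the normal bundle of $\ell$ in $Z$. Then $H^0(\ell,\mathfrak n(-1))=0$.
\end{lemma}

\begin{proof}
The bundle $T_{\widetilde Z}|_\ell$ is globally generated, and its map to $T_Z|_\ell$ is surjective at $M$ because of the section. So all summands of $T_Z|_\ell$ have nonnegative degree. Hence $\Hom(\PP^1,Z)$ is smooth at the inclusion $f$ of $\ell$ \cite[II.1.7]{Kol}.

We claim that every map $f_s$ near $f$ is tangent, over $Z^\circ$, to the line field
$$\mathcal L=\Lie\alpha(X)\otimes\Lie\alpha(X^t).$$
Let $\mathcal E_s$ and $\mathcal F_s$ be the pullbacks of $\Lie X$ and $\Lie X^t$ under $f_s$. By \eqref{split} and semicontinuity, $h^0(\mathcal E_s(-1))\le1$ and $h^0(\mathcal F_s(-1))\le1$. So each bundle has at most one summand of positive degree, and such a summand is $\cO(1)$. Since $df_s:\cO(2)\to\mathcal E_s\otimes\mathcal F_s$ is nonzero, both summands exist and $df_s$ lands in their tensor product. The $p$-th power map $\sigma^*\mathcal E_s\to\mathcal E_s$ kills $\sigma^*\cO(1)=\cO(p)$ for degree reasons. Over $Z^\circ$, this summand is therefore $\Lie\alpha(X)$. The same applies to $\mathcal F_s$, and the claim follows. The argument also shows that every line $\ell_{M'}$ is tangent to $\mathcal L$. So $\mathcal L\subset T_Z$ on the smooth locus of $Z^\circ$.

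Choose \'etale coordinates $u_1,\dots,u_\delta$ at $M$ in which $\ell$ is $u_2=\dots=u_\delta=0$. Then $\mathcal L$ is spanned by $\partial_1+\sum_{i\ge2}a_i\partial_i$, where the $a_i$ vanish on $\ell$. A section of $\mathfrak n$ lifts to a section $\xi=\sum\xi_i\partial_i$ of $T_Z|_\ell$, and $\xi$ is tangent to a smooth curve of maps $f_s$. Differentiating the equations $f_s^*(du_i-a_i\,du_1)=0$ with respect to $s$ gives
$$\frac{d\xi_i}{du_1}=\sum_{j\ge2}(\partial_ja_i)\,\xi_j\qquad(i\ge2).$$
So a section of $\mathfrak n$ that vanishes at $M$ vanishes there to order two. But $\mathfrak n$ embeds in $(\mathcal E\otimes\mathcal F)/\cO(2)$, which is filtered by line bundles of degree at most one. The section is therefore zero.
\end{proof}

\begin{proposition}\label{singular}
If $\delta\ge2$, then every line $\ell_M$ contains a singular point of $Z$.
\end{proposition}

\begin{proof}
Write $M=\cD v$. Since $\Lambda/M$ has length $\delta\ge2$, there is a Dieudonn\'e lattice $M_3\subset\Lambda$ containing $M$ with colength two. Put $M_\infty=FM_3+VM_3$.

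The lattice $M_3$ contains $M_2$ with colength one, so $M_1\subset M_\infty\subset M_2$. We have $M_\infty\ne M_1$, since otherwise $M_3\subset M_2$. We have $M_\infty\ne M_2$, since $v\notin F\Lambda+V\Lambda$. Thus $M_\infty\in\ell_M$.

Choose $u\in M_3\setminus M_2$, and put $M^\epsilon=\cD(v+[\epsilon]u)$. For $\epsilon$ in a neighborhood of $0$ in $\mathbb A^1$, this generator is admissible. After a Frobenius base change, $\epsilon\mapsto M^\epsilon$ is thus a morphism from a curve to $Z^\circ$. Each $M^\epsilon$ has colength two in $M_3$, so the previous paragraph gives $M_\infty\in\ell_{M^\epsilon}$. For $\epsilon\neq0$ we have $M^\epsilon\not\subset M_2$, so $\ell_{M^\epsilon}\ne\ell_M$.

Hence $\ell_M$ is not isolated in the Hilbert scheme of curves in $Z$ through $M_\infty$. If $Z$ were smooth along $\ell_M$, the tangent space to that scheme would be $H^0(\mathfrak n(-1))$. This contradicts Lemma \ref{rigid}.
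\end{proof}

\section{Reduction to a Single Slope}

We now turn to birational questions. The first step is to show that the extensions between different slopes contribute only a projective space.

\begin{proposition}\label{oneslope}
Let $N=N'\oplus N''$, where every slope of $N'$ exceeds every slope of $N''$. Let $Z'$ and $Z''$ be components for $N'$ and $N''$. Then $Z$ is birational to $Z'\times Z''\times\PP^{d'c''}$, where $d'$ is the value of $d$ for $N'$ and $c''$ is the value of $c$ for $N''$.
\end{proposition}

\begin{proof}
Let $(M',L')$ and $(M'',L'')$ be the generic lattices over $E=k(Z'\times Z'')$. Giving $e_{s,i}\in N_{m,n}^l$ the degree $i/(m+n)$ defines additive norms on $N'$ and $N''$, and hence on $\Hom(N'',N')$. The operator $\sigma(\gamma)=F\gamma F^{-1}$ on $\Hom(N'',N')\otimes C$ raises the degree by at least the gap between the slopes.

Two norms on a vector space over a complete discretely valued field have a common orthogonal basis. So $M'$ and $M''$ have bases that are orthogonal for the degree and adapted to $L'$ and $L''$. Let $f_1,\dots,f_{d'}$ be the basis vectors of $M'$ that span $M'/L'$. Let $y_1,\dots,y_{c''}$ be the basis vectors of $M''$ that span $L''/pM''$. Let $\varepsilon_{ab}:M''\to M'$ send $y_b$ to $f_a$ and kill the other basis vectors. We will use the following fact twice.

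\smallskip
$(*)$ \emph{Let $\eta=\sum_{a,b}\sum_{i\ge0}\eta_{abi}\,\sigma^i(\varepsilon_{ab})$ have integral coefficients, not all zero. Suppose that for each $(a,b)$, either $\eta_{ab0}$ is a unit or all $\eta_{abi}$ vanish. Then $\eta(L'')\not\subset L'$.}
\smallskip

Indeed, among the pairs with $\eta_{ab0}$ a unit, take one for which $\varepsilon_{ab}$ has least degree. All terms with $i\ge1$ have larger degree. So the coefficient of $f_a$ in $\eta(y_b)$ is a unit.

Adjoin variables $t_{ab}$ to $E$. Put $\tau=\sum t_{ab}\varepsilon_{ab}$ and $\gamma=\sum_{i\ge0}\sigma^i(\tau)$, and define
$$L=(1+\gamma)(L'\oplus L''),\qquad M=(1+\sigma(\gamma))(M'\oplus M'').$$
This is a Dieudonn\'e lattice, because $1+\gamma=(1+\sigma(\gamma))(1+\tau)$ and $1+\tau$ preserves $M'\oplus M''$. Let $K\subset E(t_{ab})$ be the residue field of the resulting point of $\cN_{red}$.

Intersecting with $N'$ and projecting to $N''$ can be done over $K$, and these operations recover $L'$ and $L''$. So $E\subset K$. By $(*)$, two different geometric values of $(t_{ab})$ over the same geometric point of $E$ give different lattices. So $E(t_{ab})/K$ is purely inseparable. Finally, let $\partial$ be a nonzero $E$-derivation of $E(t_{ab})$, lifted so that each $\partial t_{ab}$ is zero or a unit. Applying $(*)$ to $\partial\gamma$ shows that $\theta(\partial)\ne0$. So there is no nonzero $K$-derivation, and $K=E(t_{ab})$.

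This field has transcendence degree $\dim Z'+\dim Z''+d'c''=\delta$. It is therefore the function field of a component of $\cN_{red}$.
\end{proof}

\section{From Isoclinic Lattices to a Tower of Fields}

In this section and the next two, $N=N_{m,n}^l$, so that $c=lm$ and $d=ln$. Serre duality identifies the Rapoport-Zink spaces for $(m,n)$ and $(n,m)$, so we assume $m\le n$. We will filter $k(Z)$ by subfields $K_r$, and show that $k(Z)$ is purely transcendental over the subfield with index $\max(r^*,0)$, where
$$r^*=(l-1)mn-m-n .$$

\subsection{A Normal Form}

Let $N^i$ be the lattice spanned by the $e_{s,i'}$ with $i'\ge i$. For a lattice $A$, put $A^i=A\cap N^i$ and $\gr^iA=A^i/A^{i+1}$. Derivations preserve each $N^i$. Define
$$\Sigma=\{(a,b)\in\Z^2\mid a<d,\ b\ge1,\ am\ge bn\},\qquad \nu_i=\#\{(a,b)\in\Sigma\mid am-bn=i\}.$$
The set $\Sigma$ consists of the interior points of a $d\times c$ rectangle that lie on or below the diagonal, so $\#\Sigma=\delta$.

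The next lemma is essentially contained in \cite[Section 4]{Vie} and \cite[Section 3]{PSV}. We include the short proof.

\begin{lemma}\label{normal}
Let $v$ be admissible over a perfect field, and let $M=\cD v$ and $L=VM$.
\begin{enumerate}
\item $M^i$ is spanned by the $F^aV^bv$ with $a,b\ge0$ and $am+bn\ge i$. For $i\ge0$, the subspace $\gr^iM\subset\gr^iN$ has codimension $\nu_i$. In particular, $N^i\subset M$ for $i>lmn-m-n$.
\item The vectors $F^av$ with $0\le a<d$ give a basis of $\gr M/\gr L$. The vectors $V^bv$ with $1\le b\le c$ give a basis of $\gr L/\gr(pM)$.
\item $M$ has a unique generator of the form $e_{1,0}+\sum_{i\ge0}\sum_{s>l-\nu_i}[z_{s,i}]e_{s,i}$. The lattice $M+N^{r+1}$ and the coordinates $z_{s,i}$ with $i\le r$ determine each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the $V^bF^av$ with $0\le a<d$ and $b\in\Z$, there are $l$ in each degree. Their leading terms are $l$ consecutive $\sigma^{m+n}$-twists of one vector. By the Moore determinant, they form a basis of $\gr^iN$.

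In particular $M$ is a lattice. The $F^av$ with $0\le a<d$ form a basis of $M/VM$, so $M$ consists of the sums $\sum[x_{ab}]V^bF^av$ over $0\le a<d$ and $b\ge0$. This proves (1) and the first half of (2). The second half follows by exchanging $F$ and $V$.

The Moore determinant also shows that $\gr^iM$ projects isomorphically onto the first $l-\nu_i$ coordinates. Scaling $v$, and then subtracting elements of $M^1,M^2,\dots$, gives a generator as in (3). Suppose two such generators first differ in degree $i$. Their difference then has a leading term outside $\gr^iM$, so their lattices differ modulo $N^{i+1}$. This proves (3).
\end{proof}

There are $\delta$ coordinates $z_{s,i}$. Taking them algebraically independent gives the generic point of a component $Z$. Its function field $K$ satisfies $K^\pf=k(z_{s,i})^\pf$. For $r\ge0$, define
$$K_r=K\cap k(z_{s,i}\mid i\le r)^\pf .$$
This field is finitely generated, of transcendence degree $\nu_0+\dots+\nu_r$.

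Now let $(M,L)$ be the generic lattice over a finitely generated separable extension $R$ of $K$. By Lemma \ref{normal}(2), we can choose
$$f_a\in M^{am}\quad(0\le a<d),\qquad y_b\in L^{bn}\quad(1\le b\le c)$$
giving bases of $\gr M/\gr L$ and $\gr L/\gr(pM)$. Define forms $\theta_{ab}\in\Omega_{R/k}$ by $\theta(\partial)y_b=\sum_a\theta_{ab}(\partial)f_a$.

\begin{lemma}\label{forms}
The forms $\theta_{ab}$ with $(a,b)\in\Sigma$ are linearly independent, and the others vanish.
\end{lemma}

\begin{proof}
The vanishing holds because $\partial y_b\in M^{bn}$. As $R/K$ is separable, the image of $\theta$ is the generic tangent space of $Z$. This has dimension $\delta=\#\Sigma$.
\end{proof}

\subsection{Splitting Off a Projective Space}

The inequality $am-bn>r^*$ can be rewritten as
\begin{equation}\label{corner}
(d-1-a)m+(b-1)n<mn .
\end{equation}
For $(a,b)\in\Sigma$ it forces $b\le m$. Hence $\nu_r\le1$ for $r>r^*$.

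\begin{proposition}\label{translate}
Suppose $r>\max(r^*,0)$ and $\nu_r=1$. Then $K_r$ is purely transcendental over $K_{r-1}$.
\end{proposition}

\begin{proof}
Write $r=a_0m-b_0n$ with $(a_0,b_0)\in\Sigma$, so $b_0\le m$. We will translate the coordinate $z_{l,r}$ without extracting any $p$-th roots from $K$.

Let $(M,L)$ be the generic lattice over $K$. For $1\le b\le m$, the space $\gr^{bn}L$ is a line. Choose $y_b$ so that its leading term has first coordinate $1$, and put $v=V^{-1}y_1$. Over $K^\pf$, the vector $v$ generates $M$, and $y_b$ has the same leading term as $V^bv$.

For $i<mn$, the space $\gr^iM$ is zero or is spanned by some $p^jF^av$ or $p^jy_b$. With the convention $y_{m+1}=0$ in this proof, we can therefore write
\begin{equation}\label{system}
y_b-V^{-1}y_{b+1}=u_b+\sum_{a\ge0}T_{ab}F^av+\sum_{b'=1}^{m}S_{b'b}\,y_{b'}\qquad(1\le b\le m).
\end{equation}
Here $u_b\in M^{mn}$, the sums are finite with coefficients in $C(K)$, and each of their terms lies in $N^{bn+1}$. For $b=m$ we take $u_m=y_m$ and both sums empty.

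Over $C(K(t))$, regard \eqref{system} as a system in new unknowns $y_b'$, with $v'=V^{-1}y'_1$ in place of $v$. Add $tF^{a_0}v'$ to the right side of equation $b_0$. We solve for the differences $y'_b-y_b$. The left side acts bijectively on $\prod_bN^{bn+j}$ for each $j$, and the terms on the right that involve the unknowns raise $j$. So successive approximation gives a solution with $y_b'-y_b\in N^{bn+r}$. Its coefficients lie in the $p$-adic completion of $C(K)[t]$, it specializes to $(y_b)$ at $t=0$, and
\begin{equation}\label{shift}
v'\equiv v+t^{p^{b_0}}V^{-b_0}F^{a_0}v\pmod{N^{r+1}} .
\end{equation}

Let $L'$ be spanned by $L^{mn+n}$, the $y'_b$, and the $pF^av'$ with $a\ge0$. Then $M'=C\cdot V^{-1}L'$ is spanned by $M^{mn}$, the $V^{-1}y_b'$, and the $F^av'$. The matrix $1-S$ is invertible, because $p$ divides $S_{b'b}$ for $b'\le b$. So the equations show that $M'$ is also spanned by $M^{mn}$, the $y'_b$, and the $F^av'$. It follows that $pM'\subset L'\subset M'$, and we have a $K(t)$-point of $\cN$.

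We claim that $M'=\cD v'$ over $K(t)^\pf$. If $am+bn\ge mn$, then $F^aV^b(v-v')\in N^{mn+r}$. Since $r>r^*$, Lemma \ref{normal}(1) gives $N^{mn+r}\subset\cD v'$, and hence $M^{mn}\subset\cD v'$. So $M'/\cD v'$ is generated by the $y_b'$, which lie in $VM'$. As $V$ is topologically nilpotent, this quotient is zero.

The coordinates $z'_{s,i}$ of $M'$ lie in $K[t]^\pf$ and specialize to the $z_{s,i}$ at $t=0$. They are therefore algebraically independent, and $M'$ defines an embedding $K\to K(t)$. By \eqref{shift},
$$z'_{s,i}=z_{s,i}\quad(i<r),\qquad z'_{l,r}=z_{l,r}+\lambda t^{p^{b_0}},$$
where $\lambda$ is the coordinate of $V^{-b_0}F^{a_0}v$ in the line $\gr^rN/\gr^rM$. It lies in $K_0^\pf$, and it is nonzero by the proof of Lemma \ref{normal}.

The embedding thus sends $K_r$ into $K(t)\cap K_r(t)^\pf=K_r(t)$. The formulas show that it defines a nontrivial rational action of $\G_a$ on a model of $K_r$, with field of invariants $K_{r-1}$. In any characteristic, the function field of a variety with a nontrivial rational $\G_a$-action is purely transcendental of degree one over the field of invariants \cite[Theorem 1 and its proof]{Pop}.
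\end{proof}

\begin{corollary}\label{product}
If $l=1$, or if $l=2$ and $m=1$, then $Z$ is rational. In all other cases $r^*\ge0$, the field $K$ is purely transcendental over $K_{r^*}$, and $K_{r^*}$ has transcendence degree $\beta>0$.
\end{corollary}

\begin{proof}
The first two cases are those with $r^*<0$. There $K$ is purely transcendental over $K_0$. The field $K_0$ is $k$ if $l=1$, and is rational by L\"uroth's theorem if $l=2$. If $r^*\ge0$, then \eqref{corner} has $(m+1)(n+1)/2-1$ solutions in $\Sigma$. Subtracting this from $\delta$ gives $(l+1)(r^*+1)/2=\beta$.
\end{proof}

\section{Truncated Lattices and Rational Curves}

From now on assume $r^*\ge0$. The goal of this section is to show that no further $\PP^1$ can be split off, in the following strong sense.

\begin{proposition}\label{nocurves}
Let $E$ be finitely generated over $k$, and let $K\subset E(t)$ be a separable extension. Then $K_{r^*}\subset E$.
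\end{proposition}

It suffices to prove that $z_{s,r}\in E^\pf$ for $0\le r\le r^*$. We do this by induction on $r$, in Lemmas \ref{base} and \ref{step}.

\subsection{Cycles of Truncations}

For an interval of integers $w=[i,j]$ and a lattice $A$, put $A_w=A^i+N^{j+1}$. We call $j-i$ the width of $w$. Write $P=pM$. Then $P_w\subset L_w\subset M_w$, and
\begin{equation}\label{frob}
M_w=C\cdot V^{-1}L_{w+n},\qquad P_w=C\cdot FL_{w-m}.
\end{equation}
Derivations preserve $M_w$ and $P_w$. For the generic lattice, $M_w/L_w$ has as a basis the $f_a$ with $am\in w$, and $L_w/P_w$ has as a basis the $y_b$ with $bn\in w$.

Suppose that
\begin{equation}\label{range}
1\le b_0\le m,\qquad a_0\le d-n-1,\qquad a_0m\ge b_0n .
\end{equation}
Starting from $w_0=[b_0n,a_0m]$, we form the cycle of $m+n$ intervals
$$w_0\to w_0+n\to\dots\to w_0+mn\to w_0+mn-m\to\dots\to w_0 .$$
All of them lie in $[n,(d-1)m]$. We write $w\to w^+$ for a step of the cycle. There are two kinds:
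\begin{itemize}
\item In a \emph{$V$-step}, $w^+=w+n$. The left end of $w$ is a multiple of $n$, and $M_w$ is the Frobenius pullback of $L_{w^+}$.
\item In an \emph{$F$-step}, $w^+=w-m$. The right end of $w$ is a multiple of $m$, and $P_w$ is the Frobenius pullback of $L_{w^+}$.
\end{itemize}

\subsection{Comparing Degrees}

\begin{lemma}\label{base}
The coordinates $z_{s,0}$ lie in $E^\pf$.
\end{lemma}

\begin{proof}
If $l\ge3$, take $(a_0,b_0)=(n,m)$. If $l=2$, then $2\le m<n$, and we take $a_0m-b_0n=1$ with $0<a_0<n$. In both cases \eqref{range} holds, and the width $\rho\in\{0,1\}$ is less than $m$.

Let $(M,L)$ be the generic lattice over $E(t)$. For $w=[i,j]$ in the cycle, $L_w/N^{j+1}$ is a subspace of $(N^i/N^{j+1})\otimes E(t)$. It extends to a subbundle $U_w$ of the corresponding trivial bundle $\mathcal V$ on $\PP^1_E$. Put $\mu_w=-\deg U_w\ge0$. We claim that
\begin{equation}\label{degree}
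p\mu_{w^+}\le2\mu_w .
\end{equation}

Consider a $V$-step. If $w$ contains no multiple of $m$, then $M_w=L_w$ and $p\mu_{w^+}=\mu_w$. Otherwise $M_w/L_w$ extends to a line subbundle $Q\subset\mathcal V/U_w$ of degree $\mu_w-p\mu_{w^+}$. The derivations of $E$ and the derivation $d/dt$ act on $\cO_{\PP^1_E}$, and together they span $\Der(E(t)/k)$. By Lemma \ref{forms}, one of them induces a nonzero map $U_w\to Q$. Its kernel is a subsheaf of $\mathcal V$, so has degree at most zero. Thus $\deg Q\ge-\mu_w$, which is \eqref{degree}.

Consider an $F$-step. If $w$ contains no multiple of $n$, then again $p\mu_{w^+}=\mu_w$. Otherwise $L_w/P_w$ extends to a quotient line bundle $Q$ of $U_w$, of degree $p\mu_{w^+}-\mu_w$. Some derivation induces a nonzero map $Q\to\mathcal V/U_w$. The target is globally generated of degree $\mu_w$, so $\deg Q\le\mu_w$. This is again \eqref{degree}.

The left ends of the $V$-steps run through all residues modulo $m$. So exactly $\rho+1$ of these intervals contain a multiple of $m$. The same count holds for the $F$-steps and $n$. Going around the cycle gives
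$$p^{m+n}\mu_{w_0}\le4^{\rho+1}\mu_{w_0}.$$
If $\rho=1$, then $m+n\ge5$. So $\mu_{w_0}=0$, except possibly when $p=2$ and $m=n=1$.

In that case the cycle consists of a line $U_1$ and a plane $U_2$, with $U_1\subset\sigma^*U_2$ and $\sigma^*U_1\subset U_2$. Both instances of \eqref{degree} must be equalities. Now $d/dt$ vanishes at infinity, so \eqref{degree} is strict whenever $d/dt$ induces a nonzero map. Hence $d/dt$ preserves $U_1$ and $U_2$, and both descend to $E(t^p)$. The descended subspaces satisfy the same inclusions, and each is still moved by a derivation of $E$. So the argument applies again, with degrees divided by $p$. This can continue forever only if the degrees are zero.

Thus $U_{w_0}$ is constant, and the line $\gr^{b_0n}L$ is defined over $E$. This line is spanned by the leading term of $V^{b_0}v$, which proves the lemma.
\end{proof}

\subsection{Comparing Poles}

\begin{lemma}\label{step}
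Let $1\le r\le r^*$, and suppose $z_{s,i}\in E^\pf$ for all $i<r$. Then $z_{s,r}\in E^\pf$.
\end{lemma}

\begin{proof}
If $r\ge m$, take $b_0=1$ and $a_0$ minimal with $a_0m-n\ge r$. If $r<m$, take $a_0m-b_0n=r$ with $0<a_0<n$. In both cases \eqref{range} holds; in the first this uses $r\le r^*=(d-n-1)m-n$. The width $\rho$ satisfies
$$r\le\rho<\min(2r,\,r+m).$$

Let $E_1=E(t_1)$ for a new variable $t_1$. Let $(M',L')$ be the generic lattice over $E(t)\subset E_1(t)$. Let $(M,L)$ be the lattice over $E_1$ obtained by replacing $t$ with $t_1$. The vectors $f_a,y_b$ and the forms $\theta_{ab}\in\Omega_{E_1/k}$ will refer to $(M,L)$. By hypothesis, the normalized generators satisfy $v'\equiv v\pmod{N^r}$.

\emph{The difference of the two lattices.} Let $A$ be one of $P,L,M$. Lemma \ref{normal}(1) gives $A^i+N^{i+r}=A'^i+N^{i+r}$ for all $i$. Since $\rho<2r$, for $w=[i,j]$ in the cycle we get
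$$A_w+N^{i+r}=A'_w+N^{i+r},\qquad A_w\cap N^{i+r}=A'_w\cap N^{i+r}.$$
So there is a unique linear map
$$\varphi_{A,w}:A_w\to N^{i+r}/(A_w\cap N^{i+r})\qquad\text{with}\qquad u+\varphi_{A,w}(u)\in A'_w .$$
Its target is killed by $p$, since $\rho<r+m$. In bases defined over $E_1$, it is therefore a matrix with entries in $E_1(t)$.

Fix a closed point of $\PP^1_{E_1}$, with local ring $\cO$ and uniformizer $\pi$. Let $q_w\ge0$ be the largest pole order there of an entry of $\varphi_{L,w}$. By \eqref{frob}, the largest pole order of $\varphi_{M,w}$ in a $V$-step, and of $\varphi_{P,w}$ in an $F$-step, is $pq_{w^+}$. We will bound it using derivations $\partial$ of $E_1$, extended by $\partial t=0$. Write $\sim$ for equality up to terms with pole order at most $q_w$.

\emph{A $V$-step.} Let $i=bn$. The restriction of $\varphi_{M,w}$ to $L_w$ is induced by $\varphi_{L,w}$, so we only need to bound $\varphi_{M,w}(f_a)$ for $am\in w$. Lift $\varphi_{L,w}(y_b)$ to $\sum g_\alpha x_\alpha$. Here the $x_\alpha\in N^{i+r}$ are defined over $C(E_1)$, and the reductions of the $g_\alpha$ have pole order at most $q_w$. Apply $\partial$ to $y_b+\sum g_\alpha x_\alpha\in L'_w$. The result lies in $M'_w$, and this gives
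\begin{equation}\label{vstep}
\sum_{am\in w}\theta_{ab}(\partial)\,\varphi_{M,w}(f_a)\ \sim\ \sum(\partial g_\alpha)\,x_\alpha .
\end{equation}
Let $S_w$ be the set of forms $\theta_{ab}$ that occur on the left.

\emph{An $F$-step.} Let $j=am$, and let $u\in P_w$ be defined over $C(E_1)$. Lift $\varphi_{P,w}(u)$ to
$$\sum g_\alpha x_\alpha+\sum_{i+r\le bn\le j}h_by_b,$$
where the $x_\alpha$ lift an $E_1$-basis of $N^{i+r}/(L_w\cap N^{i+r})$. The $g_\alpha$ are the entries of $\varphi_{L,w}(u)$, so we only need to bound the $h_b$. Since $\partial$ preserves $P_w$ and $P'_w$, the derivative of this lift is congruent to $\varphi_{L,w}(\partial u)$ modulo $L_w$. Hence
\begin{equation}\label{fstep}
\sum_b h_b\,\theta(\partial)y_b\ \sim\ -\sum(\partial g_\alpha)\,x_\alpha .
\end{equation}
The coefficient of $f_a$ on the left is $\sum_bh_b\theta_{ab}(\partial)$. Let $S_w$ be the set of forms $\theta_{ab}$ that occur in this coefficient.

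\emph{Going around the cycle.} By Lemma \ref{forms}, we can choose derivations dual to $S_w$. Then \eqref{vstep} or \eqref{fstep} gives
$$pq_{w^+}\le q_w+1,\qquad\text{and}\qquad q_{w^+}=0\ \text{ if }\ q_w=0 .$$
Taking the maximum over the cycle shows that every $q_w$ is at most $1$.

Both relations extend linearly to $\partial\in\Der(E_1/k)\otimes\cO$. Consider the linear form $\lambda(\partial)=\partial\pi\bmod\pi$. If $\lambda$ is zero, or is not in the span of $S_w$ over $\cO/\pi$, then the dual derivations can be chosen with $\lambda(\partial)=0$. Such derivations do not increase pole orders, so $pq_{w^+}\le q_w\le1$ and $q_{w^+}=0$. The sets $S_{w_0}$ and $S_{w_0+mn}$ are disjoint, because the first has $a\le a_0$ and the second has $a=a_0+n$. Their spans meet in zero, so this applies to at least one of these two steps. Hence one $q_w$ vanishes, and then all of them do.

So $\varphi_{L,w_0}$ has no poles on $\PP^1_{E_1}$, and is defined over $E_1$. Evaluating it on $V^{b_0}v$ shows that the class of $V^{b_0}(v'-v)$ in $\gr^{r+b_0n}N/\gr^{r+b_0n}L$ is defined over $E_1^\pf$. The map
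$$V^{b_0}:\gr^rN/\gr^rM\to\gr^{r+b_0n}N/\gr^{r+b_0n}L$$
is bijective. This is clear if $b_0=1$. Otherwise $r=a_0m-b_0n$, so the degrees $r+bn$ with $0<b<b_0$ are not multiples of $m$, and $\gr M=\gr L$ in those degrees. It follows that the degree $r$ coordinates of $v'$ lie in $E(t_1)^\pf\cap E(t)^\pf=E^\pf$.
\end{proof}

This completes the proof of Proposition \ref{nocurves}.

\section{Pluricanonical Forms}

We keep the assumption $r^*\ge0$. In this section the same truncations are used to construct pluricanonical forms on $K_{r^*}$.

We need the determinant line bundle of Bhatt-Scholze \cite{BS}. Let $B$ be a projective variety. A family $A$ of Witt vector lattices over $B^\pf$ has a class $H(A)=\det(N^i/A)\in\mathrm{Pic}(B)\otimes\Q$, independent of $i\ll0$. It is the pullback of an ample class on the Witt vector affine Grassmannian. So it is nef, and it is big if the family is generically injective. If $A'\subset A$ and $A/A'$ is a vector bundle, then $\det(A/A')=H(A')-H(A)$. Frobenius pullback multiplies $H$ by $p$.

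\begin{proposition}\label{gentype}
If $p>h$, then $K_{r^*}$ is the function field of a variety of general type.
\end{proposition}

\begin{proof}
Let $w$ be an interval of width $r^*$. The pair $(M_{w-n},L_w)$ is a Dieudonn\'e lattice over $K$, and so defines a point $X_w\in\cN(K)$. By Lemma \ref{normal}(1), it depends only on $v$ modulo $N^{r^*+1}$. So it is defined over $K\cap K_{r^*}^\pf=K_{r^*}$. Only finitely many $X_w$ are nonconstant. We choose a normal projective model $B$ of $K_{r^*}$ to which they all extend.

Put $H_w=H(L_w)$. By \eqref{frob}, the vector bundles $\mathcal P_w=L_w/P_w$ and $\mathcal Q_w=M_w/L_w$ on $B$ satisfy
$$\det\mathcal P_w=pH_{w-m}-H_w,\qquad\det\mathcal Q_w=H_w-pH_{w+n}.$$
They are a quotient of $(\Lie X_w^t)^\vee$ and a subbundle of $\Lie X_w$. Modulo torsion, the differential of $X_w$ factors through a map $\theta_w:\mathcal P_w\to\mathcal Q_w\otimes\Omega_B$. Over $K$, its entries are the $\theta_{ab}$ with $am,bn\in w$. So the $\beta$ forms $\theta_{ab}$ indexed by
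$$\Sigma^*=\{(a,b)\in\Sigma\mid am-bn\le r^*\}$$
are a basis of $\Omega_{K_{r^*}/k}\otimes K$. We will take their wedge product in two ways, by rows and by columns.

For the rows, let $w_b=[bn,bn+r^*]$, and let $\rho_b\le d-1$ be the rank of $\mathcal Q_{w_b}$. For $1\le b<c$, dividing $\mathcal P_{w_b}$ by the $y_{b'}$ with $b'>b$ gives a line at the generic point. After modifying $B$, it extends to a quotient line bundle $\mathcal A_b=L_{w_b}/L''$. Its class is $-H_{w_b}+H(L'')$.

Locally on $B$, lift a generator of each $\mathcal A_b$ to $\xi_b\in\mathcal P_{w_b}$. Take the wedge product, over all $b$, of the $\rho_b$ components of $\theta_{w_b}(\xi_b)$. Changing $\xi_b$ alters these components only by forms from the rows $b'>b$ of $\Sigma^*$. So the product does not depend on the lifts, and it is nonzero. It defines a nonzero map to $\Omega_B^\beta/\text{torsion}$ from the line bundle
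$$D_1=\sum_{b=1}^{c-1}\big(\rho_b\mathcal A_b-\det\mathcal Q_{w_b}\big)=\sum_{b=1}^{c-1}\big(pH_{w_{b+1}}-(\rho_b+1)H_{w_b}\big)+(\text{nef}).$$

For the columns, let $w^a=[am-r^*,am]$, and let $\rho^a\le c-1$ be the rank of $\mathcal P_{w^a}$. For $1\le a<d$, we may assume that the line spanned by $f_a$ extends to a subbundle $\mathcal B_a=L'''/L_{w^a}$ of $\mathcal Q_{w^a}$. Its class is $H_{w^a}-H(L''')$. Applying the construction above to the transposes of the $\theta_{w^a}$ gives a nonzero map to $\Omega_B^\beta/\text{torsion}$ from
$$D_2=\sum_{a=1}^{d-1}\big(\det\mathcal P_{w^a}-\rho^a\mathcal B_a\big)=\sum_{a=1}^{d-1}\big(pH_{w^{a-1}}-(\rho^a+1)H_{w^a}\big)+(\text{nef}).$$

In $D_1+D_2$, the negative coefficients of any one $H_w$ add up to at least $-(d+c)=-h$. Each $H_w$ that has a negative coefficient also occurs with coefficient $p$. This is clear except for $w_1$ and $w^{d-1}$, and for these we have $w_1=w^{d-n-1}$ and $w^{d-1}=w_{m+1}$. Since $p>h$, the class $D_1+D_2-H_{w_1}$ is nef. The point $X_{w_1}$ is the lattice $M+N^{r^*+1}$, so $H_{w_1}$ is big by Lemma \ref{normal}(3). Hence $D_1+D_2$ is big.

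Sections of multiples of $D_1+D_2$ give pluricanonical forms that are, locally on $B$, polynomials in K\"ahler differentials. Since $B$ is proper, every normal model maps to $B$ in codimension one. So these forms are regular on its smooth locus.
\end{proof}

\section{Summary of Results and the $\GL_6$ Rapoport-Zink Space}

\subsection{Proof of Theorem A}

Part (1) was proved in Section 3.

For each isoclinic summand of $N$, let $B_j$ be a point if $r^*<0$, and a projective model of $K_{r^*}$ otherwise. Put $B=\prod B_j$. By Proposition \ref{oneslope} and Corollary \ref{product}, $B$ has dimension $\beta$ and $Z$ is birational to $\PP^{\delta-\beta}\times B$. The variety $B$ is unirational, since $k(B)$ lies in the perfection of a purely transcendental field.

Let $E$ be finitely generated over $k$. We claim that
\begin{equation}\label{dagger}
\text{if }k(B)\subset E(t)\text{ is separable, then }k(B)\subset E .
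\end{equation}
It is enough to check this for each $B_j$ of positive dimension. Write $K=k(B_j)(\mathbf s)$ for a tuple of variables $\mathbf s$. Then $K\subset E(\mathbf s)(t)$ is separable. Proposition \ref{nocurves} gives $k(B_j)\subset E(\mathbf s)\cap E(t)=E$, as claimed. In particular $B$ is not separably uniruled, which proves (2).

Part (3) follows by taking external products of the forms constructed in Proposition \ref{gentype}.

The last condition in (4) says that $\beta=0$, and then $Z$ is rational by (2). A rational variety is separably unirational. Finally, suppose that $k(Z)\subset k(t_1,\dots,t_e)$ is separable. Applying \eqref{dagger} to each variable gives $k(B)=k$, so $\beta=0$. \qed

\subsection{Proof of Theorem B}

The first paragraph of Theorem B is the case $m=n=1$, $l=g$ of Theorem A. Now let $g=3$, so that $\delta=3$.

The differentials $\sum x_i^p\,dy_i$ and $\sum y_i^p\,dx_i$ of the equations of $Y$ are independent everywhere. So $Y$ is a smooth complete intersection of ample divisors of bidegrees $(p,1)$ and $(1,p)$. It is connected, $H^1(Y,\cO)=0$, and its canonical bundle is $\cO(p-2,p-2)$. This proves the last sentence of the theorem. The cone over the Segre variety is Cohen-Macaulay, so the projective cone $\widehat Y$ over $Y$ is Cohen-Macaulay too. As it is smooth away from the vertex, it is normal.

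We have $N^1/N^3=\gr^1N\oplus\gr^2N=k^3\oplus k^3$. View $Y$ as the variety of pairs of a line $U_1\subset\gr^1N$ and a plane $U_2\subset\gr^2N$ with $U_1\subset\sigma^*U_2$ and $\sigma^*U_1\subset U_2$. Let $\widetilde Y\to Y$ be the $\PP^1$-bundle of lattices $L\supset N^3$ with
$$U_2\subsetneq L/N^3\subsetneq U_1\oplus\gr^2N .$$
The two inclusions defining $Y$ give $L\subset M$ and $pM\subset L$. So Proposition \ref{dictionary}, applied on affine charts, gives a morphism $\widetilde Y\to\cN_{red}$.

Since $\Hom(U_1,\gr^2N/U_2)=\cO(1,1)$, the bundle $\widetilde Y$ is the blow-up of $\widehat Y$ at its vertex. The exceptional divisor $S$ is the section $L=N^2$. Our morphism contracts $S$, so by normality it factors through a morphism $\iota:\widehat Y\to\cN_{red}$.

Away from $S$, we have $U_1=\gr^1L$ and $U_2=\gr^2L$. So $L\mapsto L/N^3$ embeds $\widetilde Y\setminus S$ in a Grassmannian, and $\theta$ is the differential of this embedding. Thus $\iota$ is injective, and it is unramified away from the vertex. Along $S$, the map $\theta$ sends the normal bundle $\Hom(\gr^2N/U_2,U_1)$ into $\Hom(\gr^2N,\gr^1N)$ by the natural inclusion. This is the Segre embedding, so the cotangent space of $\cN\otimes k$ surjects onto that of $\widehat Y$ at the vertex.

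Therefore $\iota$ is proper, injective and unramified, and so it is a closed immersion. Its image has dimension $3$, so it is a component of $\cN_{red}$. \qed

\section{Unitary Shimura Varieties}

It remains to pass from the Rapoport-Zink space to the Shimura variety and prove Theorem C. Let $G$ be the unitary similitude group, and let $K^p\subset G(\mathbb A_f^p)$ be the level away from $p$.

Because $p$ splits, the Rapoport-Zink space $\cN_{\GU}$ of the basic isogeny class is a disjoint union of copies of $\cN$, indexed by $\Z$, for $N=N_{c/l,\,d/l}^{\,l}$. See \cite[Section 7]{Fox} for signature $(2,2)$ and \cite[Section 3]{PSV} in general. The uniformization theorem \cite[Theorem 6.30]{RZ} gives an isomorphism
$$\mathcal M^{bas}\cong I(\Q)\backslash\big(\cN_{\GU,red}\times G(\mathbb A_f^p)/K^p\big),$$
where $I$ is an inner form of $G$. The right side is a finite disjoint union of quotients $\Gamma\backslash\cN_{\GU,red}$, with $\Gamma$ discrete in $I(\Q_p)$. For small $K^p$, these groups act freely and the quotient maps are \'etale.

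We now argue as in \cite[Section 6]{Vol}. Each $\Gamma$ has finitely many orbits of irreducible components. For a representative $Z$ of an orbit, only finitely many $\gamma\in\Gamma$ satisfy $\gamma Z\cap Z\ne\emptyset$, because $Z$ is a bounded family of lattices. Replace $K^p$ by an open normal subgroup small enough to exclude all such $\gamma\neq1$. For this level and all smaller ones, every component $Z$ maps injectively to $\mathcal M^{bas}$. The map is also proper and unramified, so it identifies $Z$ with a component of $\mathcal M^{bas}$.

The remaining assertions follow from Theorem A. We have $\delta=((c-1)(d-1)+l-1)/2$, which is at most one exactly when $\min(c,d)=1$ or $c+d\le5$. The condition in Theorem A(4) holds exactly when $l=1$ or $\min(c,d)=2$. \qed

\end{document}
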